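\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\Fo}{\mathbb F}
\newcommand{\ii}{\mathrm i}
\newcommand{\g}{\mathfrak g}
\newcommand{\cL}{c_{\rm L}}
\newcommand{\bL}{\mathbf L}
\newcommand{\bH}{\mathbf H}
\newcommand{\ba}{\mathbf a}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}

\title{Liouville conformal blocks and the quantum Weil--Petersson metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
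Takhtajan and Teo obtained from perturbative Liouville theory a formal
deformation of the Weil--Petersson metric, and asked for its non-perturbative
meaning. We construct such a metric from probabilistic Liouville theory, in
every genus and for every $\gamma\in(0,2)$. It is a real-analytic K\"ahler
metric whose classical limit is the Weil--Petersson metric. Unlike that limit,
it is complete, and in fact bi-Lipschitz to the Teichm\"uller metric. The
proof rests on two further results. We find the exact leading asymptotics of
Liouville correlation functions at every stratum of the Deligne--Mumford
boundary. We also show that, at every point of moduli space, the derivatives of
all orders of the Liouville conformal blocks are linearly independent functions
of the internal momenta.
\end{abstract}
\tableofcontents

\section{Introduction}

The classical Liouville action is a K\"ahler potential for the Weil--Petersson
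metric~\cite{ZT}. Friedan and Shenker~\cite{FS} proposed to describe every
conformal field theory by Hermitian geometry over the moduli space of stable
curves. For Liouville conformal field theory (LCFT), Takhtajan~\cite{Tak} and
Takhtajan--Teo~\cite{TT} developed this picture in perturbation theory. Their
Ward identities produce a formal series of $(1,1)$-forms which starts with the
Weil--Petersson form. In~\cite[Section~9]{TT} they ask for the geometric meaning
of the quantum corrections and for a non-perturbative understanding of the
series.

LCFT has since been constructed probabilistically~\cite{DKRV,GRV}, and it
satisfies Segal's axioms and the conformal bootstrap~\cite{GKRV1,GKRV2}. Wu and
Xu~\cite{WX} derived its Ward identities on a pair of pants from the first
variation of the anomaly, and deduced smoothness in the marked points. We
study the mixed second variation in the moduli, and obtain a non-perturbative
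version of the metric of Takhtajan and Teo.

Fix $\gamma\in(0,2)$ and $\mu>0$, and set
\[
 Q=\frac\gamma2+\frac2\gamma,\qquad \cL=1+6Q^2,\qquad
 \Delta_\alpha=\frac\alpha2\Big(Q-\frac\alpha2\Big),\qquad
 \delta:=\Delta_Q=\frac{\cL-1}{24}>1 .
\]
We consider closed surfaces of genus $\g$ with $n\geq0$ marked points, where
\begin{equation}\label{eq:weights}
 d:=3\g-3+n\geq1,\qquad \alpha_1,\dots,\alpha_n\in(Q/2,Q].
\end{equation}
At the endpoint, $V_Q:=\lim_{\alpha\uparrow Q}V_\alpha/(Q-\alpha)$ is the cusp
insertion; compare~\cite{DKRV2}. We write
$Z_g=\langle\prod_iV_{\alpha_i}(x_i)\rangle_{\Sigma,g}$. The main case is the
partition function, $n=0$. Cusps appear when it degenerates.

\medskip
\textbf{1. The quantum Weil--Petersson metric.}
Let $\pi$ be the universal curve over the Teichm\"uller space
$\mathcal T_{\g,n}$, with sections $x_i$. Choose a smooth family of smooth
conformal metrics $g=e^\sigma|dz|^2$ on its fibers. Put
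$dd^c=\frac{\ii}{2\pi}\partial\bar\partial$, and let $\Theta_g=dd^c\sigma$ be
the Chern form of the relative canonical bundle. Define
\begin{equation}\label{eq:omega}
 \omega:=dd^c\log Z_g+\frac{\cL}{24}\,\pi_*(\Theta_g^2)
 +\sum_{i=1}^n\Delta_{\alpha_i}\,x_i^*\Theta_g .
\end{equation}
We will see that $\omega$ does not depend on $g$. If $n=0$ and $g$ is
hyperbolic, then $\pi_*(\Theta_g^2)$ is a multiple of the Weil--Petersson
form~\cite{Wol2}. We normalize the latter by
$\pi_*(\Theta_g^2)=\omega_{\rm WP}/2\pi^2$.

\begin{theorem}[Quantum Weil--Petersson metric]\label{thm:metric}
Let $\gamma\in(0,2)$ and assume~\eqref{eq:weights}.
\begin{enumerate}[(i)]
\item The form $\omega$ is a real-analytic K\"ahler form on
$\mathcal T_{\g,n}$, invariant under the pure mapping class group.
\item Its metric is bi-Lipschitz to the Teichm\"uller metric. It is complete,
has bounded curvature, and gives finite volume to the moduli space.
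\item If $n=0$, then
$\omega=\frac{\cL}{48\pi^2}\,\omega_{\rm WP}+dd^cf_\gamma$ with $f_\gamma$
locally uniformly bounded as $\gamma\to0$. In particular,
$\frac{48\pi^2}{\cL}\,\omega\to\omega_{\rm WP}$ as currents.
\end{enumerate}
\end{theorem}

The Weil--Petersson metric is incomplete~\cite{Mas}. Thus the quantum
corrections push the boundary of moduli space to infinite distance, however
small $\gamma$ is. McMullen~\cite{McM} obtained a K\"ahler metric in the same
bi-Lipschitz class by adding to $\omega_{\rm WP}$ terms built from truncated
length functions; see also~\cite{LSY}. Here the correction is produced by the
path integral. The constants in (ii) depend on $\gamma,\g,n$ and the weights.
We compare $\omega$ with the series of~\cite{TT} only at leading order.

\medskip
\textbf{2. Factorization at stable curves.}
Let $Z(q)$ be the correlation function of a plumbing family $X_q$, with
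parameters $q=(q_e)_{e\in E}$ and flat cylindrical necks; see
Section~\ref{sec:plumbing}.

\begin{theorem}[Factorization]\label{thm:fact}
Assume~\eqref{eq:weights}. Let $q^0\in\D^E$, and let $E_0=\{e:q_e^0=0\}$ be the
set of nodes of $X_{q^0}$. Let $Z_1,\dots,Z_l$ be the correlation functions of
the components of its normalization, with $V_Q$ inserted at both preimages of
each node. Then
\begin{equation}\label{eq:fact}
 \lim_{q\to q^0}\;Z(q)\prod_{e\in E_0}|q_e|^{\frac1{12}}
 \Big(\log\frac1{|q_e|}\Big)^{\frac32}
 =C\prod_{a=1}^lZ_a(q^0)>0,
\end{equation}
where $C$ depends on $q^0$ only through $E_0$.
\end{theorem}

No condition is imposed on the relative rates at which the nodes form. The
exponent $3/2$ was obtained by Baverez~\cite{Bav} for the one-point torus and by
Baverez--Wong~\cite{BW} for the four-point sphere. In higher genus, upper bounds
near the boundary were proved in~\cite{GRV}. The logarithmic factor
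in~\eqref{eq:fact} is the source of completeness.

\medskip
\textbf{3. Derivatives of conformal blocks.}
The bootstrap formula of~\cite{GKRV2} can be written as
\begin{equation}\label{eq:boot}
 Z(q)=\prod_{e\in E}|q_e|^{-\cL/12}\;\|\cF(q)\|^2_{L^2(\R_+^E,\rho(P)dP)},
\end{equation}
where $\cF(q)$ is the conformal block, viewed as a function of the internal
momenta $P$. It gives $\omega\geq0$ at once. Strict positivity is harder,
because the blocks are only known as power series and we need information at
every point of moduli space.

\begin{theorem}[Linear independence]\label{thm:jets}
Assume~\eqref{eq:weights}. Let $X_{q^0}$ be smooth, and suppose that $q$ is a
system of local coordinates on $\mathcal T_{\g,n}$ at $q^0$. Then the vectors
$\partial_q^I\cF(q^0)$, $I\in\N^E$, are linearly independent.
\end{theorem}

The Ward identities turn Virasoro insertions into derivatives of blocks.
Theorem~\ref{thm:jets} says that no further linear relation with coefficients
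independent of $P$ holds, even at a single surface. The blocks were recently
extended to all of Teichm\"uller space by
Baverez--Guillarmou--Kupiainen--Rhodes--Xie~\cite{BGKRX}. For weights in
$(Q/2,Q)$, our results show that the resulting map to projective Hilbert space
is an immersion, and that the Fubini--Study metric pulls back to a complete
metric.

To prove Theorem~\ref{thm:jets}, we show that a relation among Liouville blocks
also holds for free-field blocks of the same central charge, which are explicit
enough to rule it out. Charge conservation makes the Fock modules involved
non-unitary. The main step is a subexponential bound for their decomposition
into Verma modules. Background charges and screening operators are classical
tools~\cite{DF,KR}.

\medskip
\textbf{Organization of the paper.}
Section~\ref{sec:prelim} fixes the plumbing families and lists the results on
LCFT that we use. Section~\ref{sec:corr} proves Theorem~\ref{thm:fact} and
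computes $\omega$ in plumbing coordinates. Section~\ref{sec:jets} proves
Theorem~\ref{thm:jets}. Section~\ref{sec:app} deduces Theorem~\ref{thm:metric}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Plumbing families}\label{sec:plumbing}

A pair of pants is $\widehat\C\setminus\bigcup_{j=1}^3\psi_j(\D)$, where the
$\psi_j$ are univalent near $\overline\D$ and the sets $\psi_j(\overline\D)$ are
disjoint. Let $\Gamma$ be a connected trivalent graph with first Betti number
$\g$ and $n$ legs. It has $2\g-2+n$ vertices, and its set $E$ of edges has $d$
elements. Attach a pair of pants to each vertex, so that each leg and each
half-edge carries a coordinate $w=\psi_j^{-1}$.

For $q\in\D^E$, the curve $X_q$ is obtained from these spheres by the
identifications $ww'=q_e$ on the annuli $\{|q_e|<|w|<1\}$. It has a node when
$q_e=0$. Its marked points $x_i$ are the centers of the discs at the legs, and
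we put $D=\sum_ix_i$. We write $C_e$ for a circle $|w|=\text{const}$ in the
annulus of $e$.

The metric $g_q$ equals $|dw|^2/|w|^2$ on the annuli. On each pair of pants and
each leg disc it is a fixed \emph{admissible} metric, that is, one of this form
near the boundary. We take it equal to $|dw|^2$ near the marked points, and set
$Z(q):=Z_{g_q}$.

\begin{lemma}\label{lem:coord}
Let $X$ be a stable marked curve, with a topological pants decomposition of the
complement of its nodes and marked points. There is a plumbing family of this
type with $X=X_{q^0}$, such that $q$ is an orbifold chart of
$\overline{\mathcal M}_{\g,n}$ at $q^0$.
\end{lemma}

\begin{proof}
Use small discs at the marked points and at the branches of the nodes. For the
other edges, use thin collars of the hyperbolic geodesics, with $w$ the
coordinate of the annular cover. Then $\partial/\partial\arg q_e$ is a non-zero
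multiple of the Fenchel--Nielsen twist. The twists form a basis of a Lagrangian
subspace for the Weil--Petersson K\"ahler form~\cite{Wol1}, hence a complex
basis of the tangent space to the stratum of $X$. The parameters which open the
nodes complete these coordinates to a chart~\cite[Chapter~XI]{ACG}.
\end{proof}

At a smooth curve, the cotangent space is $H^0(K^2(D))$. Up to a universal
constant, $q_e\partial_{q_e}$ pairs with $\varphi=\varphi(w)dw^2$ as
\begin{equation}\label{eq:pair}
 \varphi_e:=\frac1{2\pi\ii}\oint_{C_e}w\,\varphi(w)\,dw .
\end{equation}
Hence $\varphi\mapsto(\varphi_e)_{e\in E}$ is an isomorphism onto $\C^E$
wherever $q$ is a chart.

\subsection{Amplitudes and eigenstates}

Let $\mathcal H$ be the Liouville Hilbert space of functions of a field on the
circle. Let $c$ be the zero mode of that field and $c_-=\min(c,0)$. Let $\bH$ be
the Hamiltonian, and let $\Psi_\alpha$ be the primary states. We use the
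following results.

\begin{enumerate}[({A}1)]
\item \emph{Segal's axioms}~\cite[Sections~4--6]{GKRV2}. The amplitudes
$\mathcal A_\Sigma$ are almost everywhere positive kernels, and sewing is
contraction of kernels up to a positive constant. Up to constants independent of
$\alpha$ and $q$, a leg disc of weight $\alpha<Q$ has amplitude $\Psi_\alpha$,
and the annulus with parameter $q=e^{-t+\ii\theta}$ has amplitude
$|q|^{-\cL/12}U_q$. Here $U_q=e^{-t\bH}R_\theta$, where the rotation $R_\theta$
is unitary, commutes with $\bH$, and fixes $\Psi_\alpha$. Correlation functions
are diffeomorphism invariant, and
\begin{equation}\label{eq:weyl}
 \log\frac{Z_{e^ug}}{Z_g}=\cL S(g,u)-\sum_i\Delta_{\alpha_i}u(x_i),\qquad
 S(g,u)=\frac1{96\pi}\int_\Sigma(|du|_g^2+2K_gu)\,dv_g ,
\end{equation}
where $K_g$ is the scalar curvature.

\item \emph{Weighted bounds}. If $\Sigma$ has $b\geq1$ boundary circles and no
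marked points, then
$\prod_je^{-\beta_j(c_j)_-}\mathcal A_\Sigma\in\mathcal H^{\otimes b}$ for all
real $\beta_j$ with $\sum_j\beta_j<-Q\chi(\Sigma)$. This is the integrated form
of the pointwise bound~\cite[Theorem~4.4]{GKRV2}.

\item \emph{Spectral theory} \cite{GKRV1}, \cite[Theorem~1.2]{BGKRV}. The map
$\alpha\mapsto e^{\beta c_-}\Psi_\alpha\in\mathcal H$ is holomorphic on
$|\operatorname{Re}\alpha-Q|<\beta$. One has
$\Psi_{2Q-\alpha}=R(2Q-\alpha)\Psi_\alpha$ near $Q$, with $R(Q)=-1$. The
spectrum of $\bH$ is $[2\delta,\infty)$ and descendants have energy at least
$2\delta+1$. The spectral projector of $[2\delta,2\delta+\frac12]$ is therefore
\[
 \mathbf E=\frac1{2\pi}\int_0^1\Psi_{Q+\ii P}\,
 \langle\,\cdot\,,\Psi_{Q+\ii P}\rangle\,dP .
\]
\end{enumerate}

By (A3), $\Psi_Q=0$. Set
\[
 \Phi_\alpha:=\Psi_\alpha\quad(\alpha<Q),\qquad
 \Phi_Q:=\lim_{\alpha\uparrow Q}\frac{\Psi_\alpha}{Q-\alpha}\geq0 .
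\]
The function $\Phi_Q$ is not zero. Indeed, the pairing of $\Psi_\alpha$ with a
disc carrying two weights in $(Q/2,Q)$ is a three-point function, and the DOZZ
formula~\cite{KRV} has a simple zero at $\alpha=Q$.

\subsection{Ward forms and conformal blocks}

Let $V(h)$ be the Verma module of central charge $\cL$ and weight $h$. Let
$\mathrm{Sh}_h(\nu,\nu')$ be its Shapovalov matrix in the basis given by the
monomials $\bL_{-\nu}$, and let $\bL_\nu$ be the adjoint monomial. With
$b=\gamma/2$, put
\[
 h_{r,s}=\delta-\tfrac14(rb+s/b)^2,\qquad\text{so that}\quad
 h_{r,-s}=h_{r,s}+rs .
\]
The \emph{Kac weights} are the $h_{r,s}\leq0$ with $r,s\geq1$. The Kac
determinant at level $N$ is a non-zero multiple of
$\prod_{rs\leq N}(h-h_{r,s})^{\mathsf p(N-rs)}$, where $\mathsf p$ counts
partitions~\cite{KR}.

Fix a pair of pants and three positive-energy Virasoro modules of central charge
$\cL$. A meromorphic vector field $v$ with poles only at the $\psi_j(0)$ acts on
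their tensor product by $T(v)=\sum_{j,k}v_{j,k}\bL_k^{(j)}$, where
$\psi_j^*v=-\sum_kv_{j,k}w^{k+1}\partial_w$. We call a trilinear form $W$ a
\emph{Ward form} if $W\circ T(v)=s(v)W$ for all $v$, with scalars $s(v)$.

The scalars are the same for all non-zero Ward forms. Indeed, the commutation
relations determine $s$ on commutators, and every $v$ is a sum of commutators:
if $\psi_3(0)=\infty$, then
$2f\partial=[\partial,zf\partial]-[z\partial,f\partial]$. They are the
Schwarzian integrals of~\cite[Theorem~1.1]{WX}.

On Verma modules, a Ward form is determined by its value on the highest-weight
vectors. To see this, use vector fields vanishing at two of the three points to
remove a negative mode at the third. Each step lowers the total level. If the
value on the highest-weight vectors is $1$, we call the form \emph{normalized}.
Its coefficients are then polynomials in the weights, of degree at most the
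total level. By~\cite{GKRV2} and~\cite[Section~4]{WX}, the holomorphic factor of
the Liouville pair-of-pants amplitude is the normalized Ward form.

Place $V(h_e)$ on each edge and the highest-weight vector of
$V(\Delta_{\alpha_i})$ on each leg. For $N\in\N^E$, let $F_{h,N}$ be the
contraction of the normalized Ward forms with the matrices
$\mathrm{Sh}_{h_e}^{-1}$ at the levels $N_e$. Set
\[
 \cF_h(q):=q^h\sum_NF_{h,N}\,q^N,\qquad q^h=\prod_eq_e^{h_e},
\]
with local branches of $\log q_e$. The vector $\cF(q)$ is the function
$P\mapsto\cF_h(q)$, where $h_e=\delta+P_e^2/4$.

\begin{enumerate}[({A}1),start=4]
\item \emph{Bootstrap}~\cite[Theorem~1.1]{GKRV2}. If all $\alpha_i\in(Q/2,Q)$,
then the series converges on $\D^E$ for almost every $P$, and~\eqref{eq:boot}
holds. The density $\rho$ is the product of the DOZZ constants of the vertices,
with weights $Q\pm\ii P_e$ at the two ends of $e$, times a positive factor
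continuous in $(\alpha,P)$.
\end{enumerate}

The density $\rho$ is continuous, and positive on $(0,\infty)^E$. Indeed, the
DOZZ special function satisfies $\Upsilon(Q-z)=\Upsilon(z)$, is real on $\R$,
and has no zero in $0<\operatorname{Re}z<Q$. The arguments in the DOZZ
denominators lie in this strip, and the corresponding factors are positive or
occur in conjugate pairs. Each edge contributes $|\Upsilon(Q+\ii P_e)|^2$ to the
numerator, and each leg contributes $\Upsilon(\alpha_i)>0$. The last factor has
a simple zero at $Q$. So $\rho/\prod_i(Q-\alpha_i)$ extends continuously to all
the weights~\eqref{eq:weights}, with the same positivity.

\section{Liouville correlations in plumbing coordinates}\label{sec:corr}

In this section we prove Theorem~\ref{thm:fact}. We then extend the bootstrap
formula to cusp insertions and identify $\omega$ with $dd^c\log Z(q)$.

\subsection{Long cylinders and factorization}

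\begin{lemma}\label{lem:cyl}
Let $\beta>0$, $\varpi=e^{\beta c_-}$ and $t=-\log|q|$. The map
$q\mapsto t^{3/2}e^{2\delta t}\,\varpi U_q\varpi$ extends continuously from
$\D\setminus\{0\}$ to $\D$ in Hilbert--Schmidt norm. Its value at $0$ has kernel
$(8\pi)^{-1/2}(\varpi\Phi_Q)\otimes(\varpi\Phi_Q)$.
\end{lemma}

\begin{proof}
By (A2) for an annulus, $\varpi e^{-\epsilon\bH}$ is Hilbert--Schmidt for every
$\epsilon>0$. Together with strong continuity of $U_q$ and $U_q^*$, this gives
continuity away from $0$. For $t\geq1$,
\[
 \|\varpi U_q(1-\mathbf E)\varpi\|_{\rm HS}
 \leq\|\varpi e^{-\bH}\|_{\rm HS}\;e^{-(t-1)(2\delta+1/2)},
\]
which is negligible. The kernel of $e^{2\delta t}\varpi U_q\mathbf E\varpi$ is
\[
 \frac1{2\pi}\int_0^1e^{-tP^2/2}\,
 (\varpi\Psi_{Q+\ii P})\otimes\overline{(\varpi\Psi_{Q+\ii P})}\,dP .
\]
By (A3), $\varpi\Psi_{Q+\ii P}=-\ii P\varpi\Phi_Q+O(P^2)$ in $\mathcal H$. It
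remains to use $\int_0^\infty P^2e^{-tP^2/2}dP=\sqrt{\pi/2}\,t^{-3/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fact}]
If all $\alpha_i<Q$, then (A1) gives
\begin{equation}\label{eq:contract}
 Z(q)=C\prod_e|q_e|^{-\cL/12}\int\prod_v\mathcal A_v\,\prod_eU_{q_e}\,
 \prod_i\Phi_{\alpha_i}.
\end{equation}
Here $\mathcal A_v$ is the amplitude of the pair of pants at the vertex $v$, and
the integral is over all boundary fields. We suppress an orientation reversal at
one end of each edge. It is unitary, and it fixes $c$ and $\Phi_\alpha$.

Choose $\beta_i\in(Q-\alpha_i,Q/2)$ for the legs and a small $\beta>0$ for the
half-edges. Since $d\geq1$, no vertex has three legs, so the three exponents at
each vertex have sum less than $Q$. By (A2) and Cauchy--Schwarz, the integral is
a bounded multilinear function of the vectors
$e^{\beta_ic_-}\Phi_{\alpha_i}\in\mathcal H$ and of the kernels
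$\varpi U_{q_e}\varpi\in\mathcal H^{\otimes2}$.

It follows from (A3) that the limit defining $V_Q$ exists locally uniformly in
$q$. Thus~\eqref{eq:contract} and~\eqref{eq:weyl} hold for all the
weights~\eqref{eq:weights}. The same argument covers a three-point sphere with
at least one weight equal to $Q$.

Since $2\delta-\cL/12=-1/12$, Lemma~\ref{lem:cyl} shows that
$Z(q)\prod_{e\in E}|q_e|^{1/12}(-\log|q_e|)^{3/2}$ extends continuously to
$\D^E$. At $q^0$, each edge of $E_0$ is replaced by a constant multiple of
$\Phi_Q\otimes\Phi_Q$. The integral then splits into the
integrals~\eqref{eq:contract} of the components of the normalization. These are
positive, because the amplitudes are positive and $\Phi_\alpha\geq0$ is
non-zero.
\end{proof}

The continuity on $\D^E$ shows that~\eqref{eq:fact} holds locally uniformly in
$(q_e^0)_{e\notin E_0}$.

\subsection{The block map}

\begin{lemma}\label{lem:blocks}
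Assume~\eqref{eq:weights}. If $\alpha_i=Q$, replace $\rho$ by the limit of
$\rho/(Q-\alpha_i)$.
\begin{enumerate}[(i)]
\item The map $q\mapsto\cF(q)\in L^2(\rho)$ is locally holomorphic,
and~\eqref{eq:boot} holds.
\item The series $\sum_NF_{h,N}q^N$ converges locally uniformly in
$(h,q)\in(\delta,\infty)^E\times\D^E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that all $\alpha_i<Q$. Average~\eqref{eq:boot} over the torus
$|q_e|=r$, where $0<r<1$. Parseval's identity gives
\begin{equation}\label{eq:parseval}
 \sum_N\int\rho(P)\,|F_{h,N}|^2\,r^{2\sum_e(h_e+N_e)}\,dP
 \leq r^{d\cL/12}\max_{|q_e|=r}Z(q).
\end{equation}
So the series for $\cF$ converges in $L^2(\rho)$, locally uniformly in $q$, and
$\cF$ is holomorphic.

Now let some of the $\alpha_i$ tend to $Q$, and divide by the corresponding
factors $Q-\alpha_i$. The right side of~\eqref{eq:parseval} stays bounded. Taking
$r>\max_e|q_e|$, we see that large $P$ and large $N$ contribute uniformly little
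to $\sqrt\rho\,\cF(q)\in L^2(dP)$. For bounded $P$ and $N$ the terms converge
uniformly. Hence~\eqref{eq:boot} and~\eqref{eq:parseval} pass to the limit. This
proves (i).

Write $F_{h,N}=A(h)/B(h)$, where $B$ is the product of the Kac determinants.
Both polynomials have degree at most $R=e^{O(\sqrt{|N|})}$ in each variable. On
a cube $I\subset(\delta,\infty)^E$ of side at most $1/R$, the denominator varies
by a bounded factor, because the Kac weights are non-positive. Expansion in
Legendre polynomials gives
\[
 \sup_I|A|\leq(R+1)^d|I|^{-1/2}\|A\|_{L^2(I)} .
\]
Cover a compact set by cubes of side comparable to $1/R$. With
\eqref{eq:parseval}, we obtain $|F_{h,N}|\leq C_r\,r^{-|N|}$ on this set, for
every $r<1$. This proves (ii).
\end{proof}

\subsection{The curvature form}

By Lemmas~\ref{lem:coord} and~\ref{lem:blocks} and by~\eqref{eq:weyl}, the
function $Z_g$ is smooth and positive for every smooth family $g$.

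\begin{lemma}\label{lem:curv}
The form~\eqref{eq:omega} does not depend on $g$. In a plumbing family,
\begin{equation}\label{eq:FS}
 \omega=dd^c\log Z(q)=dd^c\log\|\cF(q)\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Replacing $g$ by $e^ug$ adds $dd^cu$ to $\Theta_g$. On a fiber,
$\Theta_g=-K_g\,dv_g/4\pi$. Hence $\pi_*(\Theta_g^2)$ changes by
\[
 dd^c\,\pi_*\big(2u\,\Theta_g+u\,dd^cu\big)=-24\,dd^cS(g,u).
\]
By~\eqref{eq:weyl}, the changes of the three terms of~\eqref{eq:omega} cancel.

Now take $g=g_q$. On each pair of pants and each leg disc, $\Theta_g$ is pulled
back from a fixed Riemann surface. Near the closed annuli it vanishes, because
$\log|w|^2$ is pluriharmonic. Therefore $\Theta_g^2=0$ and $x_i^*\Theta_g=0$.
The second equality in~\eqref{eq:FS} follows from~\eqref{eq:boot}.
\end{proof}

\section{Derivatives of conformal blocks}\label{sec:jets}

In this section we prove Theorem~\ref{thm:jets}. Its conclusion is equivalent to
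positive definiteness of all the matrices
$(\partial^I\bar\partial^JZ(q^0))_{|I|,|J|\leq k}$. This property is preserved
by holomorphic changes of coordinates, and by multiplying $Z$ by $|f|^2$ with
$f$ holomorphic and non-vanishing. By Lemma~\ref{lem:curv}, it does not depend
on the plumbing chart.

By Lemma~\ref{lem:coord}, we may therefore choose $\Gamma$. If $\g\geq1$, we
take a cycle with $\g-1$ chords and $n$ legs, so that no edge disconnects
$\Gamma$. If $\g=0$, we take any tree.

Let $\cD$ be a polynomial in the operators $q_e\partial_{q_e}$, with constant
coefficients, such that $\cD\cF(q^0)=0$. We must show that $\cD=0$. By
Lemma~\ref{lem:blocks}(ii), the relation holds for all weights, not only almost
all:
\begin{equation}\label{eq:rel}
 \cD\cF_h(q^0)=0\qquad\text{for every }h\in(\delta,\infty)^E .
\end{equation}

\subsection{Fock modules}

Write $\cL=m+12\kappa^2$ with $m=\lceil\cL\rceil-1\geq25$ and $\kappa>0$. Then
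$\kappa^2/2\leq1/24$. We number the coordinates of $\C^m$ from $0$, use the
bilinear dot product, and put $\lambda=(\ii\kappa,0,\dots,0)$.

Let $\ba_k$ be $\C^m$-valued Heisenberg modes, with
$[\ba_k^i,\ba_l^j]=k\,\delta_{ij}\delta_{k,-l}$. For $p\in\C^m$, let $\Fo(p)$ be
the Fock module on which $\ba_0=p+\lambda$. All these modules have the same
underlying space, graded by the level, with its standard Hermitian norm. The
operators
\[
 \bL_k=\frac12\sum_l:\!\ba_{k-l}\cdot\ba_l\!:-(k+1)\,\lambda\cdot\ba_k
\]
give a Virasoro representation of central charge $\cL$. The vacuum has weight
$h(p)=(p\cdot p+\kappa^2)/2$, and the representation is unitary for real
$p$~\cite{KR}. We will need momenta in $\ii\R\times\R^{m-1}$.

If none of the numbers $h(p)+k$, $k\in\N$, is a Kac weight, then
\[
 \Fo(p)=\bigoplus_{k\geq0}V(h(p)+k)\otimes\mathrm{Prim}_k ,
\]
where $\mathrm{Prim}_k$ is the space of primary vectors of level $k$. Let
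$\Pi_k$ be the projector onto the $k$-th summand.

\begin{lemma}[Subexponential decomposition]\label{lem:proj}
Let $p\in\ii\R\times\R^{m-1}$ with $h(p)>\delta$. There is a constant $C$ such
that, for all $k$ and $N$, the norm of $\Pi_k$ at level $N$ is at most
$\exp(C\sqrt N\log(N+2))$.
\end{lemma}

\begin{proof}
With $m$ fixed, $\Pi_k$ is continuous in $\kappa$, and the constant obtained
below is locally uniform in $\kappa$. So we may assume that $b^2$ is
transcendental. Then two Kac weights with different labels never differ by an
integer.

Write $p=(\ii\tau,p')$. We treat $\tau\geq0$; for $\tau<0$, use the lower
half-plane below. Consider the modules $\Fo(z,p')$, $z\in\C$, whose vacuum
weight is $h(z)=h(p)+(z^2+\tau^2)/2$.

\emph{Step 1: the poles are simple.} At level $N$, and for $j\leq N$, define
\[
 E_j=\sum_{|\nu|=|\nu'|=N-j}\bL_{-\nu}\,
 \mathrm{Sh}^{-1}_{h(z)+j}(\nu,\nu')\,\bL_{\nu'} .
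\]
For generic $z$, this operator preserves every summand. It is the identity on
the $j$-th summand and vanishes on the later ones. Hence
\begin{equation}\label{eq:prod}
 1-\Pi_0-\dots-\Pi_k=(1-E_k)\cdots(1-E_0),
\end{equation}
and $\Pi_k$ is a rational function of $z$.

A pole $z_0$ satisfies $h(z_0)+j=h_{r,s}$ for a unique triple $(j,r,s)$ with
$j\geq0$ and $r,s\geq1$. Also $h'(z_0)\neq0$, since $h(0)>\delta$. The module
$V(h_{r,s})$ contains the irreducible module $V(h_{r,-s})$. At each level, the
dimension of this submodule equals the order of vanishing of the Kac
determinant. So it is the whole radical of the Shapovalov form, and
$\mathrm{Sh}^{-1}$ has at most a simple pole. Only the factor containing $E_j$
can be singular in~\eqref{eq:prod}. Thus the pole of $\Pi_k$ is at most simple.

\emph{Step 2: $\Pi_k$ is regular at $z_0$ unless $k=j$ or $k=j+rs$.} Let
$k\neq j$. Since $\Pi_k$ commutes with the Virasoro action,
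\begin{equation}\label{eq:lift}
 \Pi_k=\sum_{\nu,\nu'}\bL_{-\nu}\,\mathrm{Sh}^{-1}_{h(z)+k}(\nu,\nu')\,
 \big(\Pi_k|_{\text{level }k}\big)\,\bL_{\nu'} .
\end{equation}
It suffices to consider level $k$, where $\Pi_k=(1-E_{k-1})\cdots(1-E_0)$.
Suppose that its residue is non-zero.

The image of the residue consists of primary vectors, since $\bL_l\Pi_k=0$ at
level $k$ for $l>0$. It also lies in the submodule $M\subset\Fo(z_0,p')$
generated by the levels below $k$. Indeed, $M$ contains the image of the residue
of $E_j$ and the images of the other operators $E_i(z_0)$, $i<k$.

The module $M$ has a finite filtration whose quotients are highest-weight
modules of weights $h(z_0)+i$ with $i<k$. One of these quotients must then
contain a singular vector of weight $h(z_0)+k$. By Step~1, this forces $i=j$ and
$k=j+rs$.

When $k=j$, formula~\eqref{eq:lift} shows that a pole requires $rs\leq N-k$.

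\emph{Step 3: the maximum principle.} Let $k\leq N$. By Step~2, the poles of
$\Pi_k$ at level $N$ in the upper half-plane are among the points $\ii y$ with
\[
 y^2=\tau^2+2(h(p)-\delta)+2k+\tfrac12(rb\pm s/b)^2 .
\]
Here $rs\leq N$ for the sign $+$, and $rs\leq k$ for the sign $-$. In both cases
$y^2\geq2rs$, and $\tau/y$ is bounded away from $1$.

For real $z$ the module is unitary, so $\|\Pi_k\|\leq1$. Being rational,
$\Pi_k$ is then bounded at infinity. Apply the maximum principle to
$\Pi_k(z)\prod_y\frac{z-\ii y}{z+\ii y}$. This gives
\[
 \|\Pi_k(\ii\tau)\|\leq\prod_y\frac{y+\tau}{y-\tau}
 \leq\exp\Big(C\sum_{rs\leq N}(rs)^{-1/2}\Big).
\]
The last sum is $O(\sqrt N\log(N+2))$.
\end{proof}

Assign a momentum in $\ii\R\times\R^{m-1}$ to each leg and each half-edge. We
require the two halves of $e$ to carry $p_e$ and $-O_ep_e$, where the
\emph{twist} $O_e$ is a real orthogonal matrix fixing the coordinate $0$. Their
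Fock modules are dual for the pairing in which $\ba_k$ has transpose
$-O_e^{-1}\ba_{-k}$ for $k\neq0$. For this pairing, $\bL_k$ has transpose
$\bL_{-k}$.

Call a Ward form on Fock modules \emph{tame} if its restriction to levels at
most $N$ has norm $e^{o(N)}$. Choose a tame Ward form at each vertex. Insert the
vacuum at each leg, and contract the edges using $q_e^{\bL_0}$ and the pairing.
Denote the resulting series by $B(q)$.

\begin{proposition}[Transfer of relations]\label{prop:transfer}
Suppose that $h(p_i)=\Delta_{\alpha_i}$ for every leg and $h(p_e)>\delta$ for
every edge. Then~\eqref{eq:rel} implies $\cD B(q^0)=0$.
\end{proposition}

\begin{proof}
Put $h=(h(p_e))_e$. For $k\in\N^E$, let $B_k$ be the contraction with
$\Pi_{k_e}$ inserted on the edge $e$. Summands with different indices are
orthogonal for the pairing. On summands with the same index, the pairing is the
Shapovalov form tensored with a pairing of primary vectors. By uniqueness of
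Ward forms on Verma modules, $B_k$ is a constant multiple of $\cF_{h+k}$.

The level $N$ of Fock space has dimension $e^{O(\sqrt N)}$. By tameness and
Lemma~\ref{lem:proj}, the coefficient of $q^{h+N}$ in $B_k$ is $e^{o(|N|)}$,
uniformly in $k$. It vanishes unless $k_e\leq N_e$ for all $e$. Therefore
$B=\sum_kB_k$ converges uniformly near $q^0$, and we can apply $\cD$ term by
term.
\end{proof}

\subsection{Free-field blocks}

We recall the standard free-field Ward forms; see~\cite{FBZ}, and~\cite{Tui} for
related sewing formulas. Suppose that the momenta at a vertex satisfy
\begin{equation}\label{eq:cons}
 p_1+p_2+p_3=-\lambda .
\end{equation}
There is a unique form $W^{\rm fr}$, equal to $1$ on the vacua, with the
following property. The insertions of $J(w)=\sum_k\ba_kw^{-k-1}$ in the three
factors are the expansions of one meromorphic current on $\widehat\C$ with no
other poles. Here currents transform by
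$J\mapsto\psi'\,J\circ\psi-\lambda\psi''/\psi'$. The field
$\frac12:\!J\cdot J\!:+\lambda\cdot\partial J$ then transforms with the
Schwarzian term of central charge $\cL$. By the residue theorem, $W^{\rm fr}$ is
a Ward form.

In terms of the normalized annihilation operators $a=(\ba_k/\sqrt k)_{k\geq1}$ of
the three factors, Wick's theorem gives
\[
 W^{\rm fr}=\langle0|\exp\big(\tfrac12\,a\cdot Ga+\ell\cdot a\big).
\]
The matrix $G$ is the Grunsky matrix of $(\psi_1,\psi_2,\psi_3)$, and $\ell$
depends linearly on the momenta and on $\lambda$. The $\psi_j$ extend to larger
discs with disjoint images. So the entries of $G$ and $\ell$ decay
exponentially, and the Grunsky inequality gives $\|G\|<1$; see~\cite{RSS}. Hence
$W^{\rm fr}$ has finite norm, and in particular it is tame.

From now on, $O_e$ acts by a sign on the coordinate $1$, by a rotation of angle
$\theta_e$ on the coordinates $3,4$, and trivially on the others. Then $B$ is
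the product of a factor $B^{34}$ from the coordinates $3,4$ and a factor $B'$
from the remaining ones. We call the remaining ones the \emph{background}.

Put $p^\pm=(p^3\pm\ii p^4)/\sqrt2$. Let $\mathcal K^\pm$ be the complex vector
space of assignments $p^\pm$ which satisfy the edge conditions
and~\eqref{eq:cons}. Real momenta correspond to $p^-=\overline{p^+}$. The phases
$e^{\ii\theta_e}$ define a flat line bundle $\mathcal L$ on $X_q$. Every unitary
character which is trivial on all the circles $C_e$ arises in this way.

\begin{lemma}\label{lem:gauss}
With the forms $W^{\rm fr}$, the factors of $B$ have no zeros and depend
holomorphically on the momenta. Moreover,
\[
 B^{34}(q)=B^\circ(q)\exp\beta_q(p^+,p^-),
\]
where $B^\circ$ is independent of the momenta and $\beta_q$ is bilinear. There
are isomorphisms
$J^\pm:\mathcal K^\pm\to H^0(X_q,K\mathcal L^{\pm1}(D))$, under which leg momenta
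become residues, such that, in the notation~\eqref{eq:pair},
\begin{equation}\label{eq:rauch}
 q_e\partial_{q_e}\beta_q(p^+,p^-)=\big(J^+(p^+)\,J^-(p^-)\big)_e .
\end{equation}
\end{lemma}

\begin{proof}
The edges contribute the state
$q^h\exp(\frac12a^*\cdot\Lambda_qa^*)|0\rangle$. The matrix $\Lambda_q$ couples
the $k$-th modes of the two halves of $e$ by $-q_e^kO_e$, so $\|\Lambda_q\|<1$.
With $G$ and $\ell$ now collected over all vertices, Gaussian integration gives
\[
 B(q)=q^h\det(1-G\Lambda_q)^{-1/2}
 \exp\big(\tfrac12\,\ell\cdot\Lambda_q(1-G\Lambda_q)^{-1}\ell\big).
\]
This proves the first claim. The exponent of $B^{34}$, including $q^h$, is
quadratic in the momenta. By rotation invariance it only pairs $p^+$ with $p^-$.

Write $\langle\cdot\rangle$ for the contraction with an operator inserted on a
half-edge or a leg, divided by $B$. The differentials
$J^\pm=\sum_k\langle\ba_k^\pm\rangle w^{-k-1}dw$ are linear in $p^\pm$. The sum
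over levels converges uniformly on the circles $|w|=1$. By the maximum
principle, $J^\pm$ extends holomorphically to each pair of pants. The pairing
matches the two expansions on each annulus, up to the twist. Hence
$J^\pm\in H^0(K\mathcal L^{\pm1}(D))$.

The residues of $J^\pm$ and its periods on the $C_e$ recover $p^\pm$, so the map
$p^\pm\mapsto J^\pm$ is injective. The space $\mathcal K^\pm$ is cut out by
$2\g-2+n$ equations in $d+n$ unknowns. Its dimension is thus at least $\g-1+n$,
and at least $\g$ if $n=0$ and $\mathcal L$ is trivial. By Riemann--Roch, the
map is an isomorphism.

Finally, $q_e\partial_{q_e}\log B=\langle\bL_0\rangle$. By Wick's theorem,
$\langle\ba_{-k}\cdot\ba_k\rangle-\langle\ba_{-k}\rangle\cdot\langle\ba_k\rangle$
does not depend on the momenta. The momentum-dependent contribution of the
coordinates $3,4$ is therefore
$\sum_{k\in\Z}\langle\ba_k^+\rangle\langle\ba_{-k}^-\rangle$, which
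is~\eqref{eq:rauch}.
\end{proof}

\subsection{Choice of the background}

We now choose the background so that the hypotheses of
Proposition~\ref{prop:transfer} hold. If $n=0$, the equations~\eqref{eq:cons}
have no solution and we insert a screening operator. To show that its
contribution is non-zero we use the following theorem, which goes back to
Wermer~\cite{Wer}; see~\cite[Chapter~3]{Sto} and~\cite{IS}.

\begin{itemize}
\item[(W)] \emph{If some holomorphic one-form on $\C^l$ has non-zero integral
over a rectifiable simple closed curve, then polynomials are uniformly dense in
the continuous functions on that curve.}
\end{itemize}

\begin{lemma}\label{lem:back}
For all small $\epsilon_1,\dots,\epsilon_n\geq0$, there is a choice of
background momenta, twists and tame Ward forms with the following properties.
The background weight is $\Delta_{\alpha_i}-\epsilon_i$ on the $i$-th leg and
exceeds $\delta$ on every edge. The factor $B'_\epsilon(q)$ is continuous in
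$\epsilon$, uniformly for $q$ near $q^0$, and $B'_0(q^0)\neq0$.
\end{lemma}

\begin{proof}
The coordinates beyond $4$ carry zero momenta. Note that
$\Delta_{\alpha_i}\in(3\delta/4,\delta]$. By a \emph{flow} we mean a real
solution of the untwisted homogeneous conservation equations which vanishes on
the legs. Flows form a space of dimension $\g$.

\emph{Case $\g=0$.} Use the forms $W^{\rm fr}$ and no twists. In the coordinate
$0$, give each leg the momentum $-\ii\kappa(n-2)/n$. An edge with $j$ legs on one
side then carries $\pm\ii\kappa(1-2j/n)$. So this coordinate contributes a
number in $[0,1/24]$ to each weight.

In the plane of the coordinates $1,2$, the required leg weights prescribe leg
momenta of lengths in $(\sqrt\delta,\sqrt{2\delta}\,]$. Give every edge the
length $2\sqrt\delta$. The strict triangle inequalities hold at each vertex.
Since $\Gamma$ is a tree, the triangles can be placed one after another,
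continuously in $\epsilon$, so that the edge conditions hold. The edge weights
are at least $2\delta$. Lemma~\ref{lem:gauss} gives the claims about $B'$.

\emph{Case $\g\geq1$, $n\geq1$.} Use the forms $W^{\rm fr}$. In the coordinate
$0$, take any imaginary solution of~\eqref{eq:cons}. It contributes at most
$1/24$ to each weight.

In the coordinate $1$, twist exactly one edge by $-1$. This edge lies on a cycle,
so the conservation equations can be solved with arbitrary sources at the
vertices. We choose positive leg momenta which give the required leg weights.

Since no edge disconnects $\Gamma$, there is a flow which is non-zero on every
edge. A large multiple of it, placed in the coordinate $2$, makes all edge
weights exceed $\delta$. We conclude again by Lemma~\ref{lem:gauss}.

\emph{Case $n=0$.} Let $\xi=(\xi^0,\xi^1,0,\dots,0)$, where
\[
 \xi^0=\ii\kappa(2-2\g),\qquad \tfrac12(\xi^1)^2=1+2\kappa^2\g(\g-1).
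\]
The vertex operator from $\Fo(p)$ to $\Fo(p+\xi)$,
\[
 Y(w)=w^{\xi\cdot(p+\lambda)}
 \exp\Big(\sum_{k\geq1}\frac{\xi\cdot\ba_{-k}}k\,w^k\Big)
 \exp\Big(-\sum_{k\geq1}\frac{\xi\cdot\ba_k}k\,w^{-k}\Big),
\]
is primary of weight $\xi\cdot\xi/2-\lambda\cdot\xi=1$. So if
$\xi\cdot(p+\lambda)\in\Z$, the operator $\mathbf S=\oint Y(w)dw$ commutes with
the Virasoro action. Its norm at level $N$ is $e^{o(N)}$, because
$r^{\bL_0}Y(1)r^{\bL_0}$ is bounded for every $r<1$.

Choose one half of an edge $e_0$. At its vertex, use $W^{\rm fr}$ composed with
$\mathbf S$ in that factor. This is a tame Ward form. Use $W^{\rm fr}$ at the
other vertices. The conservation law at the chosen vertex becomes
$p_1+p_2+p_3+\xi=-\lambda$. In the coordinate $0$, the equations now have an
imaginary solution, by the choice of $\xi^0$. In the coordinate $1$, we solve
them by twisting one edge as before.

For a flow $f$, we may add $f/\xi^0$ to the momenta in the coordinate $0$. This
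keeps them imaginary and adds $f_{e_0}$ to the real number
$\xi\cdot(p_{e_0}+\lambda)$. Since $e_0$ lies on a cycle, we can make that number
an integer. After doing so, we may still add $f/\xi^0$ for any flow with
$f_{e_0}\in\Z$.

Let $y_f(w)$ be the contraction at $q^0$ of the coordinates $0,1$, with $Y(w)$ in
place of $\mathbf S$. For $|q^0_{e_0}|<|w|<1$ it is a Gaussian contraction as in
Lemma~\ref{lem:gauss}, so it is holomorphic and has no zeros. Let $\eta_f$ be the
holomorphic differential on $X_{q^0}$ with $\oint_{C_e}\eta_f=2\pi\ii f_e$. We
have $\partial_wY=\,:\!\xi\cdot J\,Y\!:$, and adding $f/\xi^0$ shifts the
expectation of the current $J^0$ by $\eta_f/\xi^0$. Hence
\[
 y_f(w)=C_f\,y_0(w)\exp\int^w\eta_f,\qquad C_f\neq0 .
\]

We claim that $\oint y_f\,dw\neq0$ for some $f$. Choose a basis
$f^1,\dots,f^\g$ of flows with $f^1_{e_0}=1$ and $f^j_{e_0}=0$ for $j\geq2$. The
functions $u=\exp\int^w\eta_{f^1}$ and $u_j=\int^w\eta_{f^j}$, $j\geq2$, are
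single-valued on $C_{e_0}$. If the claim fails, then
\[
 \oint_{C_{e_0}}u^k\exp\Big(\sum_{j\geq2}s_ju_j\Big)\,y_0\,dw=0
 \qquad(k\in\Z,\ s_j\in\R).
\]
Differentiating in the $s_j$, we see that $y_0\,dw$ annihilates all polynomials
in $(u,u^{-1},u_2,\dots,u_\g)$. These functions embed $C_{e_0}$ in
$\C^{\g+1}$, because the Abel--Jacobi map is injective. Also
$\oint u^{-1}du=2\pi\ii$. By (W) we get $y_0=0$, a contradiction.

Fix such an $f$. Then use the coordinate $2$, as in the previous case, to make
the edge weights exceed $\delta$. The other factors of $B'$ have no zeros, so
$B'(q^0)\neq0$.
\end{proof}

\subsection{Proof of linear independence}

\begin{proof}[Proof of Theorem~\ref{thm:jets}]
Suppose that $\cD\neq0$. Let $k$ be its order and $\varsigma$ its principal
symbol. Through~\eqref{eq:pair}, $\varsigma$ is a non-zero homogeneous
polynomial of degree $k$ on $H^0(X_{q^0},K^2(D))$.

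\emph{Step 1: $\varsigma(\eta^+\eta^-)=0$ whenever
$\eta^\pm\in H^0(K\mathcal L^{\pm1}(D))$ have no common pole.} Here $\mathcal L$
is any bundle given by twists $\theta_e$. Write $\eta^\pm=J^\pm(\mathsf
u^\pm)$. For $|z|=|z'|=r$ with $r$ small, take the real momenta
\[
 p^+=z\,\mathsf u^++\frac{r^2}{z'}\,\overline{\mathsf u^-},\qquad
 p^-=\overline{p^+}=z'\mathsf u^-+\frac{r^2}z\,\overline{\mathsf u^+}.
\]
At each leg, one of $\mathsf u_i^+$ and $\mathsf u_i^-$ vanishes. So the
contribution $\epsilon_i=r^2(|\mathsf u_i^+|^2+|\mathsf u_i^-|^2)$ to the leg
weight does not depend on the phases of $z$ and $z'$. The contributions to the
edge weights are non-negative. Lemma~\ref{lem:back} and
Proposition~\ref{prop:transfer} give
\[
 \cD\Big(B'_\epsilon\,B^\circ\,e^{\beta_q(p^+,p^-)}\Big)(q^0)=0 .
\]

For fixed $r$, the formulas for $p^\pm$ in terms of $z$ and $z'$ make the left
side a holomorphic function on $(\C^*)^2$. It vanishes on the torus
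$|z|=|z'|=r$, hence identically. Now fix $z,z'$ and let $r\to0$. We obtain
\[
 \cD\Big(B'_0\,B^\circ\,e^{zz'\beta_q(\mathsf u^+,\mathsf u^-)}\Big)(q^0)=0 .
\]
After division by the exponential, this is a polynomial in $zz'$.
By~\eqref{eq:rauch}, its coefficient of degree $k$ is
$B'_0(q^0)B^\circ(q^0)\,\varsigma(\eta^+\eta^-)$. The first two factors are
non-zero, so the claim follows.

\emph{Step 2: $\varsigma=0$.} Let $0\neq\varphi\in H^0(K^2(D))$. If $\g=0$, let
$\eta^-$ be a differential with simple poles at $x_1,x_2$ and no zeros. If
$\g=1$, let $\eta^-$ be a non-zero holomorphic differential. In both cases
Step~1 applies to $\eta^+=\varphi/\eta^-$, with $\mathcal L$ trivial.

Let $\g\geq2$. Over the connected manifold
$\mathrm{Pic}^0(X_{q^0})\setminus\{\mathcal O\}$, the spaces
$H^0(K\mathcal L(D))\oplus H^0(K\mathcal L^{-1})$ form a holomorphic vector
bundle. The function $\varsigma(\eta^+\eta^-)$ is holomorphic on its total
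space. The bundles of Step~1 form a real torus of dimension $\g$ in
$\mathrm{Pic}^0$. This torus is Lagrangian for the intersection form, hence
totally real. By the identity theorem, $\varsigma(\eta^+\eta^-)=0$ for every
non-trivial $\mathcal L$. The trivial bundle is covered by Step~1.

Now choose an effective divisor $A$ of degree $2\g-2$ contained in the zero
divisor of the section $\varphi$ of $K^2(D)$. Define $\mathcal L$ by
$K\mathcal L^{-1}=\mathcal O(A)$. Let $\eta^-$ be a section with divisor $A$, and
put $\eta^+=\varphi/\eta^-$. We get $\varsigma(\varphi)=0$.

Thus $\varsigma=0$ in every genus, a contradiction.
\end{proof}

\section{Applications}\label{sec:app}

We now combine Theorems~\ref{thm:fact} and~\ref{thm:jets} to prove
Theorem~\ref{thm:metric}.

\subsection{Positivity and completeness}

\begin{proof}[Proof of Theorem~\ref{thm:metric}(i)]
By~\eqref{eq:FS}, $\omega$ is closed and real-analytic. The squared length of a
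tangent vector $v\neq0$ is a positive multiple of
\[
 \|\cF\|^2\|\partial_v\cF\|^2-|\langle\partial_v\cF,\cF\rangle|^2 ,
\]
which is positive by Theorem~\ref{thm:jets}. Invariance under the pure mapping
class group follows from diffeomorphism invariance and Lemma~\ref{lem:curv}.
\end{proof}

The weights on the components of a normalization again lie in $(Q/2,Q]$. So each
component carries a K\"ahler form $\omega_a$ on its own Teichm\"uller space. For
a three-point sphere this space is a point.

\begin{proposition}[Product structure at the boundary]\label{prop:asym}
In the setting of Theorem~\ref{thm:fact}, suppose that $q$ is a chart at $q^0$.
As $q\to q^0$, the curvature of $\omega$ stays bounded and, as Hermitian forms,
\begin{equation}\label{eq:model}
 \omega=(1+o(1))\bigg(\frac{3\ii}{16\pi}\sum_{e\in E_0}
 \frac{dq_e\wedge d\bar q_e}{|q_e|^2\log^2|q_e|}+\sum_{a=1}^l\omega_a\bigg).
\end{equation}
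\end{proposition}

\begin{proof}
Take a sequence $q^j\to q^0$ and put $t_e^j=-\log|q_e^j|$. For $e\in E_0$, use the
coordinate $\zeta_e$ defined by
\[
 q_e=q_e^j\exp(t_e^j\zeta_e),\qquad\operatorname{Re}\zeta_e<1,
\]
so that $-\log|q_e|=t_e^j(1-\operatorname{Re}\zeta_e)$. Keep the other
coordinates $q'$, in a small ball around their value at $q^0$.
By~\eqref{eq:boot},
\[
 Z(q)\prod_{e\in E_0}|q_e|^{1/12}(t_e^j)^{3/2}=\|f_j(\zeta,q')\|^2
\]
for a holomorphic map $f_j$ with values in $L^2(\rho)$. By
Theorem~\ref{thm:fact}, these functions converge locally uniformly to
\[
 C\prod_{e\in E_0}(1-\operatorname{Re}\zeta_e)^{-3/2}\prod_aZ_a(q').
\]

The kernels $\langle f_j(x),f_j(y)\rangle$ are holomorphic in $(x,\bar y)$. They
are locally uniformly bounded by Cauchy--Schwarz. Such a function is determined
by its values on the diagonal. By Montel's theorem the kernels converge, and so
$\|f_j\|^2$ converges with all its derivatives.

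Apply $dd^c\log$. In the coordinates $(\zeta,q')$, the form $\omega$ converges
smoothly to
\[
 -\frac32\sum_{e\in E_0}dd^c\log(1-\operatorname{Re}\zeta_e)+\sum_a\omega_a .
\]
For every $j$, this is the form in parentheses in~\eqref{eq:model}. It is
positive definite by part (i), applied to the components. Evaluating at the
points $q^j$, where $\zeta=0$, gives both claims.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:metric}(ii)]
Take a stable curve and a chart from Lemma~\ref{lem:coord}. By
Proposition~\ref{prop:asym}, near $q^0$ our metric is comparable to
\begin{equation}\label{eq:poincare}
 \sum_{e\in E_0}\frac{|dq_e|^2}{|q_e|^2\log^2|q_e|}+\sum_{e\notin E_0}|dq_e|^2 .
\end{equation}

The same is known for the Teichm\"uller metric; compare~\cite{McM,LSY}. For the
upper bound, use that it equals the Kobayashi metric~\cite{Gar}, and apply the
Schwarz lemma to the universal cover of a punctured polydisc in the chart. For
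the lower bound, use that it is dual to the $L^1$ norm on quadratic
differentials. The differentials representing $dq_e/q_e$ have $L^1$ norm
$O(\log(1/|q_e|))$ for $e\in E_0$, and $O(1)$ otherwise~\cite{Mas}.

Finitely many such neighborhoods cover $\overline{\mathcal M}_{\g,n}$. So the two
metrics are bi-Lipschitz and the curvature of $\omega$ is bounded. Completeness
follows from that of the Teichm\"uller metric. The volume is finite
because~\eqref{eq:poincare} has finite volume near $q^0$.
\end{proof}

\subsection{The classical limit}

On the sphere, the semiclassical limit of LCFT was established in~\cite{LRV}. We
only need a bound, which we prove by a variational argument in the spirit
of~\cite{BG}.

\begin{proof}[Proof of Theorem~\ref{thm:metric}(iii)]
Let $g$ be hyperbolic, and let $X$ be the Gaussian free field with mean zero.
Let $\mathfrak v$ and $\mathfrak m$ be the area measure and the chaos measure of
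$X$, both divided by the total area. Put $M=\mathfrak m(\Sigma)$. Integrating out
the zero mode gives~\cite{GRV}
\[
 Z_g=C(\gamma,\mu,\g)\,\det{}'(\Delta_g)^{-1/2}\;\E[M^{-\vartheta}],\qquad
 \vartheta=\frac{Q(2\g-2)}\gamma=O(\gamma^{-2}).
\]
By~\eqref{eq:omega}, it suffices to prove that $\log\E[M^{-\vartheta}]=O(1)$. All
bounds below hold as $\gamma\to0$, locally uniformly in the surface. We have
\begin{equation}\label{eq:mom}
 \E M=1+O(\gamma^2),\qquad\E M^{-4}=O(1),\qquad
 \E\|\mathfrak m-\mathfrak v\|_{H^{-1}}^4=O(\gamma^4).
\end{equation}
The first bound holds because $\E\mathfrak m$ has density $1+O(\gamma^2)$. The
second follows from the existence of negative moments and Kahane's inequality.
For the third, expand the fourth centered moment in the functions
$e^{\gamma^2G_g(x_i,x_j)}-1$, where $G_g$ is the Green function. Each term
contains at least two such factors, and it is integrable for small $\gamma$.

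Jensen's inequality gives
$\log\E[M^{-\vartheta}]\geq-\vartheta\log\E M\geq-C$.

For the upper bound, replace $\mathfrak m$ by its conditional expectation given
finitely many eigenmodes of $X$. The bounds~\eqref{eq:mom} persist, by
conditional Jensen. By Fatou's lemma, it is enough to prove a bound uniform in
the number of modes. The Gibbs variational principle and Talagrand's transport
inequality~\cite{Tal} give a random function $u$ in the span of these modes,
coupled with $X$, such that
\[
 \log\E[M^{-\vartheta}]\leq\E\Big[-\vartheta\log\int e^{\gamma u}d\mathfrak m
 -\frac1{4\pi}\int|du|_g^2\,dv_g\Big].
\]
Since $u$ has mean zero, Jensen's inequality gives
\[
 \log\int e^{\gamma u}d\mathfrak m\geq\log M
 +\frac\gamma M\int u\,d(\mathfrak m-\mathfrak v).
\]
Maximizing over $u$ inside the expectation, we get
\[
 \log\E[M^{-\vartheta}]\leq\vartheta\,\E[-\log M]
 +C\vartheta^2\gamma^2\,\E\big[M^{-2}\|\mathfrak m-\mathfrak v\|^2_{H^{-1}}\big].
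\]
We have $-\log M\leq1-M+(1-M)^2/M$ and
$|1-M|\leq C\|\mathfrak m-\mathfrak v\|_{H^{-1}}$. By~\eqref{eq:mom} and
Cauchy--Schwarz, both expectations are at most $C\gamma^2$. Hence the right side
is bounded above.
\end{proof}

\end{document}
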